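# Infinitely many projectively unique 4-polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adiprasito and Ziegler constructed infinitely many projectively unique polytopes in each dimension $d\ge 69$. We construct an explicit infinite family in dimension 4, the smallest dimension in which one can exist. This settles the problem of Perles and Shephard in all dimensions and disproves the McMullen–Shephard conjecture. We also obtain at least $N^{(1-o(1))N}$ projectively unique 4-polytopes with $N$ vertices, and infinite families over every real number field. Finally, we disprove the four-dimensional case of Shephard's conjecture on subpolytopes of stacked polytopes.

## 1. Introduction

A *realization* of a $d$-polytope $P$ is a polytope in $\mathbb R^d$ whose vertices are labelled by those of $P$, so that the labelling induces an isomorphism of face lattices. We call $P$ *projectively unique* if every realization is the image of $P$ under a label-preserving projective transformation.

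### Previous results

In dimensions $d\le3$ there are only finitely many projectively unique types [Gr, §4.8]. Perles and Shephard [PS] asked whether this holds in every dimension. McMullen and Shephard conjectured that a list of eleven types is complete for $d=4$ [Mc]. Adiprasito and Ziegler [AZ] constructed:

- infinitely many projectively unique $d$-polytopes for each $d\ge69$;
- infinitely many 4-polytopes whose realization spaces have dimension at most $96$, and in dimension $d\geq 4$ a family with the bound $d(d+1)+76$;
- infinite projectively unique families that are inscribed, or that require a prescribed real number field, in unspecified large dimensions (depending on the field).

To my knowledge these bounds have not been improved. Bogart, Gouveia and Torres [BGT] record the Perles–Shephard problem as open for $4\le d\le68$, with only the eleven examples known for $d=4$.

### New results

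**Theorem 1.** *Let $n\ge75$ be a multiple of $25$, let $\zeta=e^{2\pi\sqrt{-1}/n}$, and put*
$$P_n=\operatorname{conv}\{(\zeta^i,\zeta^j):\ i+7j\not\equiv 0,\pm1,\pm7,\pm9,\pm12 \pmod{25}\}\subset\mathbb C^2=\mathbb R^4 .$$
*Then $P_n$ is a projectively unique 4-polytope with $16n^2/25$ vertices. It is inscribed in a sphere, and its realization space has dimension $24$.*

This replaces $69$ by $4$ and $96$ by $24$. The value $24=\dim \mathrm{PGL}_5(\mathbb R)$ is the minimum for a 4-polytope that is not a join.

**Theorem 2.** *As $N\to\infty$, there are at least $N^{(1-o(1))N}$ combinatorial types of projectively unique 4-polytopes with exactly $N$ vertices.*

The number of all types of 4-polytopes with $N$ vertices is $N^{O(N)}$ [Al]. So Theorem 2 is sharp up to the constant in the exponent.

**Theorem 3.** *Let $F\subset\mathbb R$ be a finite extension of $\mathbb Q$, possibly $\mathbb Q$ itself. There are infinitely many types of projectively unique 4-polytopes that are realizable over a subfield $G\subset\mathbb R$ if and only if $F\subset G$.*

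A *subpolytope* is the convex hull of a subset of the vertices. Shephard [Sh] conjectured that every $d$-polytope is combinatorially equivalent to a subpolytope of a stacked $d$-polytope. Kömhoff [Ko] proved this for $d=3$. Adiprasito and Padrol [AP] disproved it for $d=5$ and left $d=4$ open.

**Theorem 4.** *There is a 4-polytope none of whose realizations is a subpolytope of a stacked 4-polytope.*

**Theorem 5.** *For every fixed $d\ge4$, Theorems 2 and 3 hold for $d$-polytopes. There are infinitely many inscribed projectively unique $d$-polytopes with realization spaces of dimension $d(d+1)+4$. There are also infinitely many projectively unique $d$-polytopes that are not joins.*

### Method

We delete vertices from a product of two polygons. The deletions create quadrilateral 2-faces. Some of these force every realization to lie again in a product of two polygons. Others force chosen chords of the two factors to be parallel. A product of two $n$-gons has $n^2$ vertices but only $O(n)$ parameters, so there is room for all the conditions we need.

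Using prism-like facets to transmit edge directions is in the spirit of Richter-Gebert [RG]. Lemma 7 is a relative of the description of multi-Q-nets as projective translation nets [BPR]. Neither work is used in the proofs. Theorem 1 needs only Sections 2 and 3.

### Conventions

We represent a vertex $v\in\mathbb R^d$ by the vector $(1,v)\in\mathbb R^{d+1}$. A projective equivalence is then a linear isomorphism sending each vertex vector to a positive multiple of the corresponding one. A *facet form* is a linear form that vanishes on a facet and is positive on all other vertices. Passing to dual cones shows that the polar of a projectively unique polytope is projectively unique.

No three vertices of a polytope are collinear. By polarity:

**(F)** The forms of three distinct facets of a polytope are linearly independent.

## 2. Subpolytopes of a product of two polygons

By a *polygon* we mean the cyclically ordered vertex sequence of a convex polygon in $\mathbb R^2$. Let $p=(p_i)_{i\in\mathbb Z_m}$ and $q=(q_j)_{j\in\mathbb Z_n}$ be polygons with $m,n\ge 7$. For $S\subset\mathbb Z_m\times\mathbb Z_n$ put
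$$P(p,q,S)=\operatorname{conv}\{(p_i,q_j):(i,j)\in S\}.$$
All these points are vertices, since they are vertices of the product. *Column* $i$ consists of the elements of $S$ with first index $i$, and *row* $j$ of those with second index $j$.

A pair $(a,b)$ with $a\neq b$ is a *gap* of row $j$ if $(a,j),(b,j)\in S$ and none of $(a+1,j),\dots,(b-1,j)$ lies in $S$. We allow $b=a+1$.

A *row test* is a symbol $[a,b\mid c,d]$ such that $p_b-p_a$ is a positive multiple of $p_d-p_c\ne0$. The set $S$ *passes* this test if there are two adjacent rows, one with gap $(a,b)$ and the other with gap $(c,d)$. Gaps of columns and *column tests* are defined symmetrically, using $q$. We will use
$$R_i=[i-1,i+1\mid i-1,i+1],$$
$$A_i=[i-1,i+2\mid i,i+1],\qquad B_i=[i-2,i+2\mid i-1,i+1].$$
Here $R_i$ is a test for every polygon, while $A_i$ and $B_i$ are tests for regular polygons.

Call $S$ *braced* if it passes each row test $R_i$ in three different pairs of adjacent rows, and each column test $R_j$ in three different pairs of adjacent columns.

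For the rest of this section, $S$ is braced and $P=P(p,q,S)$. Every row and column then has at least three elements, so $P$ is 4-dimensional. Intersecting $P$ with faces of the product shows:

- each row and each column is the vertex set of a 2-face;
- the union of two adjacent rows, or of two adjacent columns, is the vertex set of a facet.

**Lemma 6.** *If $S$ passes $[a,b\mid c,d]$ in the adjacent rows $j,j'$, then $(a,j),(b,j),(c,j'),(d,j')$ are the vertices of a 2-face of $P$. The same holds for column tests.*

*Proof.* The two gaps give edges of the two row polygons with the same direction. They therefore have the same outer normal $\ell$, a linear form on $\mathbb R^2$. Choose an affine function $g$ with $g(q_j)=\ell(p_a)$ and $g(q_{j'})=\ell(p_c)$. The function $(x,y)\mapsto g(y)-\ell(x)$ is nonnegative on the facet formed by the two rows. Among the vertices of that facet, it vanishes exactly at the four listed ones. They span a plane because the two edges are parallel. ∎

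**Lemma 7 (product lemma).** *Every realization of $P$ is projectively equivalent, with labels, to $P(p',q',S)$ for some polygons $p',q'$.*

*Proof.* Let $w_{ij}\in\mathbb R^5$, for $(i,j)\in S$, be the vertex vectors of the realization. Let $h_i$ be the facet form of columns $i,i+1$, and $\tilde h_j$ that of rows $j,j+1$. Column $i$ spans a 3-dimensional space $V_i$, whose annihilator is $\langle h_{i-1},h_i\rangle$.

*The $h_i$ span a 3-dimensional space.* Fix $i$. There are three indices $j$ such that $S$ passes $R_i$ in rows $j,j+1$. For each of them, Lemma 6 shows that the 2-dimensional spaces
$$E_j=\langle w_{i-1,j},w_{i-1,j+1}\rangle\quad\text{and}\quad\langle w_{i+1,j},w_{i+1,j+1}\rangle$$
lie in a common 3-dimensional space. So they share a nonzero vector $z_j\in V_{i-1}\cap V_{i+1}$.

The three spaces $E_j$ are spanned by three distinct edges of the polygon formed by column $i-1$. By (F), applied to that polygon, their common intersection is $0$. Hence the $z_j$ are not all proportional, and $\dim(V_{i-1}\cap V_{i+1})\ge2$. Taking annihilators gives
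$$\dim\langle h_{i-2},h_{i-1},h_i,h_{i+1}\rangle\le3 .$$
Any three of these forms are independent by (F). As $i$ is arbitrary, $U=\langle h_i:i\in\mathbb Z_m\rangle$ has dimension 3. Likewise $\tilde U=\langle\tilde h_j:j\in\mathbb Z_n\rangle$ has dimension 3.

*The spaces $U$ and $\tilde U$ span $(\mathbb R^5)^*$.* With $i$ and the three indices $j$ as above, we have $V_{i-1}\cap\ker\tilde h_j=E_j$. This is because column $i-1$ has a vertex outside rows $j,j+1$. A vector annihilated by $U+\tilde U$ therefore lies in all three $E_j$, and is zero.

It follows that $U\cap\tilde U$ is spanned by one nonzero form $t$. Choose bases $(t,x_1,x_2)$ of $U$ and $(t,y_1,y_2)$ of $\tilde U$. These five forms are coordinates on $\mathbb R^5$.

*Normalization.* Evaluation at $w_{ij}$ is a functional on $U$ that vanishes on $h_{i-1},h_i$ and is positive on $h_{i+1}$. Up to a positive factor it thus depends only on $i$. Similarly, up to a positive factor, evaluation on $\tilde U$ depends only on $j$.

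In particular, the sign of $t(w_{ij})$ is constant on each row and on each column. Any two adjacent rows contain elements of a common column: a column test $R_j$ links rows $j-1$ and $j+1$, and all we need is the following consequence of this linking. All rows of the same parity have the same sign, and a row test $R_i$ links two adjacent rows, so the two parities have the same sign as well. Thus the sign is constant on $S$. It is nonzero because the $w_{ij}$ span $\mathbb R^5$.

Replace $t$ by $-t$ if necessary, and rescale the vertex vectors positively so that $t=1$ on them. In our coordinates we get $w_{ij}=(1,p'_i,q'_j)$. Each $h_i$ becomes an affine function that vanishes at $p'_i,p'_{i+1}$ and is positive at every other $p'_k$. So $p'$ is a polygon in the given cyclic order, and so is $q'$. ∎

**Corollary 8.** *In Lemma 7, if $S$ passes the row test $[a,b\mid c,d]$, then $p'_b-p'_a$ is parallel to $p'_d-p'_c$. The same holds for column tests and $q'$.*

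*Proof.* In $P(p',q',S)$, the direction space of the 2-face from Lemma 6 contains
$$(p'_b-p'_a,\,0),\qquad(p'_d-p'_c,\,0),\qquad(p'_c-p'_a,\;q'_{j'}-q'_j).$$
The third vector is not in the span of the first two. So the first two are dependent. ∎

## 3. The explicit family

The following recurrence is classical in the theory of affinely regular polygons; see [Co].

**Lemma 9.** *Let $(r_k)$ be a finite or cyclic sequence of distinct vertices of a convex polygon. Suppose that*
$$r_{k+2}-r_{k-1}\parallel r_{k+1}-r_k,\qquad r_{k+2}-r_{k-2}\parallel r_{k+1}-r_{k-1}$$
*whenever the terms are defined. Then there is a constant $\mu$ such that the vectors $e_k=r_{k+1}-r_k$ satisfy*
$$e_{k-1}+e_{k+1}=\mu e_k. \tag{1}$$

*Proof.* The first condition gives $e_{k-1}+e_{k+1}=\mu_ke_k$ for some $\mu_k$. Hence $r_{k+2}-r_{k-2}=\mu_{k-1}e_{k-1}+\mu_ke_k$. This vector is parallel to $e_{k-1}+e_k$, and $e_{k-1},e_k$ are independent. So $\mu_{k-1}=\mu_k$. ∎

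**Proposition 10.** *Let $p,q$ be regular $n$-gons. If $S$ is braced and passes all $A_i$ and $B_i$, both as row tests and as column tests, then $P(p,q,S)$ is projectively unique.*

*Proof.* By Lemma 7 it suffices to consider a realization $P(p',q',S)$. By Corollary 8 and Lemma 9, the edge vectors $e_k$ of $p'$ satisfy (1).

The linear map $T$ with $Te_0=e_1$ and $Te_1=e_2$ therefore satisfies $Te_k=e_{k+1}$ for all $k$. So the affine map $x\mapsto p'_1+T(x-p'_0)$ sends each $p'_k$ to $p'_{k+1}$. It fixes the centroid of the vertices and has finite order. By averaging, it preserves some Euclidean metric. In this metric the convex polygon $p'$ is equilateral and inscribed in a circle, hence regular.

Thus an affine map sends $p'$ to $p$ with labels. Another sends $q'$ to $q$. Their product sends the realization to $P(p,q,S)$. ∎

**Lemma 11.** *Let $|I|=|J|=3$. A linear map of $\mathbb R^5$ that has the nine vectors $w_{ij}=(1,p_i,q_j)$, $(i,j)\in I\times J$, as eigenvectors is scalar.*

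*Proof.* For $i\ne i'$ and $j\ne j'$, the relation $w_{ij}+w_{i'j'}=w_{ij'}+w_{i'j}$ is the only dependence among these four vectors, up to scale. So their eigenvalues agree. Hence all nine eigenvalues agree, and the nine vectors span $\mathbb R^5$. ∎

**Proof of Theorem 1.** Let
$$D=\{0,1,7,9,12,13,16,18,24\}\subset\mathbb Z_{25},\qquad S=\{(i,j)\in\mathbb Z_n^2:\ i+7j\notin D\}.$$
Then $P_n=P(p,p,S)$, where $p_i=\zeta^i$.

Fix $i$. For each residue $r$ there are $n/25\ge3$ indices $j$ with $i+7j\equiv r \pmod{25}$. For such $j$, we have $(i+s,j)\in S$ exactly when $r+s\notin D$. Likewise $(i+s,j+1)\in S$ exactly when $r+7+s\notin D$. The table lists the relevant consecutive residues, with members of $D$ in parentheses.

| $r$ | row $j$ | row $j+1$ | test passed |
|---|---|---|---|
| 9 | 8, (9), 10 | 15, (16), 17 | $R_i$ |
| 12 | 11, (12), (13), 14 | 19, 20 | $A_i$ |
| 0 | 23, (24), (0), (1), 2 | 6, (7), 8 | $B_i$ |

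So each of these row tests is passed at least three times.

For columns, note that $7D=D$ and $i+7j\equiv7(j-7i)\pmod{25}$. Hence $(i,j)\in S$ exactly when $j-7i\notin D$. The same table now applies to columns $i$ and $i-1$, with $r\equiv j-7i$. By Proposition 10, $P_n$ is projectively unique.

There are $16n^2/25$ vertices, all of norm $\sqrt2$. By periodicity, $S$ contains a set $I\times J$ with $|I|=|J|=3$. Lemma 11 shows that the realizations of $P_n$ correspond bijectively to the projective transformations that keep $P_n$ in $\mathbb R^4$. These form an open subset of $\mathrm{PGL}_5(\mathbb R)$, so the realization space has dimension 24. ∎

## 4. Counting

A *box* is a product of an interval of columns and an interval of rows, together with a prescription of which of its cells belong to $S$. Each of the row tests $R_i,A_i,B_i$ can be enforced by a box on $\{i-2,\dots,i+2\}\times\{j,j+1\}$, for any choice of $j$. Prescriptions on disjoint boxes can be met simultaneously.

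**Proof of Theorem 2.** Let $N$ be large, let $n=\lfloor N/\log N\rfloor$, and use two regular $n$-gons.

For each $i\in\mathbb Z_n$ we need five boxes: three for $R_i$, one for $A_i$ and one for $B_i$. Place them one at a time, choosing $j\in\{i+10,\dots,i+150\}$. A box shares columns with at most $44$ others, and each of those excludes at most three values of $j$. Since $132<141$, the boxes can be made disjoint.

Every cell $(x,y)$ in these boxes has $y-x\in[8,153]$ modulo $n$. Their transposes are therefore disjoint from them, and enforce the column tests. We also require $\{0,1,2\}^2\subset S$; this block misses all the boxes.

We have prescribed $c=100n+9=o(N)$ cells. Let $c_0\le c$ of them be required to lie in $S$. Every choice on the remaining cells gives a projectively unique polytope, by Proposition 10. The number of choices with $|S|=N$ is
$$\binom{n^2-c}{N-c_0}\ge\Big(\frac{n^2-c}{N}\Big)^{N-c}=N^{(1-o(1))N}.$$

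Fix one such $S$. If $S'$ gives the same combinatorial type, its polytope is a projective image of that of $S$. By Lemma 11, the projective map is determined by the images of the nine vertices indexed by $\{0,1,2\}^2$. Each has at most $n^2$ possible images. So each type occurs at most $n^{18}$ times, and the theorem follows. ∎

## 5. Number fields

We now put both polygons on the parabola $\gamma(x)=(x,x^2)$ and encode arithmetic by incidences, in the tradition of von Staudt. As in [AP], we separate an algebraic number from its conjugates by rational bounds.

Index the vertices of the polygons by their real parameters, in increasing cyclic order. Since $\gamma(b)-\gamma(a)=(b-a)(1,a+b)$, the symbol $[a,b\mid c,d]$ is a test whenever $a<c<d<b$ and $a+b=c+d$.

### The construction

If $F=\mathbb Q$, put $\Lambda=\mathbb Z$. Otherwise write $F=\mathbb Q(\theta)$, where $1/2<\theta<1$ after a rational translation. Let $\Phi(z)=\sum_{k=0}^\delta c_kz^k$ be a minimal polynomial of $\theta$ with integer coefficients. Choose integers $K\ge1$ and $h$ such that $[h/K,(h+1)/K]$ contains $\theta$ and no other root of $\Phi$. Let $H=\max(2,|c_1|,\dots,|c_\delta|)$, and put
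$$\Lambda=\Big\{\frac{a_0}K+\sum_{k=1}^\delta a_k\theta^k:\ a_k\in\mathbb Z,\ |a_1|,\dots,|a_\delta|\le H\Big\}.$$
In both cases $\Lambda$ is a finite union of cosets of $\mathbb Z$, contains $\mathbb Z$, and satisfies $\Lambda=-\Lambda$.

Fix an integer $M\ge14$, and let $n$ be large. Put
$$X=\Lambda\cap[0,M+200],\qquad Y=\{0,\dots,n-1\},$$
and let $p=(\gamma(x))_{x\in X}$ and $q=(\gamma(y))_{y\in Y}$.

We need one new kind of box. Suppose that $u>v>w>0$, that $u^2+w^2=2v^2$, and that $c\pm u,\,c\pm v,\,c\pm w\in X$. For $y_0\in\mathbb Z+\frac12$ put
$$\Psi(x,y)=(x-c)^2-u^2+\frac{u^2-v^2}{6}\Big((y-y_0)^2-\frac14\Big).$$
The *ellipse box* $\mathcal E(c;u,v,w)$ has columns $X\cap[c-u,c+u]$, and enough rows to contain every point of $X\times\mathbb Z$ with $\Psi\le0$. It prescribes that a cell belongs to $S$ exactly when $\Psi\ge0$. Changing $y_0$ translates the box vertically.

We use the following *horizontal* boxes. Each has fixed columns and may be placed at any height.

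1. Three boxes for each row test of type $R$. These refer to the two cyclic neighbours of an element of $X$ and use three columns.
2. One box, with columns $X\cap[a,b]$, for each row test $[a,b\mid c,d]$ with $a<c<d<b$ in $X$, $a+b=c+d$ and $b-a\le5$.
3. The boxes $\mathcal E(\frac72;\frac72,\frac52,\frac12)$ and $\mathcal E(7;7,5,1)$.
4. If $F\neq\mathbb Q$, the boxes $\mathcal E(2;u_k,v_k,w_k)$ for $0\le k\le\delta-2$, where
$$u_k=\theta^k+2\theta^{k+1}-\theta^{k+2},\qquad v_k=\theta^k+\theta^{k+2},\qquad w_k=-\theta^k+2\theta^{k+1}+\theta^{k+2}.$$
5. One *extra box* with columns $X\cap[0,M]$, an arbitrary fixed height and an arbitrary prescription.

The boxes in item 4 are well defined. The numbers lie in $\Lambda$, and $1/2<\theta<1$ gives $2>u_k>v_k>w_k>0$. The quadratic condition follows from the identity
$$(a+2b-c)^2+(-a+2b+c)^2-2(a+c)^2=8(b^2-ac). \tag{2}$$

The *vertical* boxes enforce column tests. For each $j\in Y$ we take three boxes for $R_j$, with indices modulo $n$. We also take one box for each test $A_j$ or $B_j$ whose indices lie in $Y$ without reduction modulo $n$. Each vertical box occupies rows $j-2,\dots,j+2$ modulo $n$, and two adjacent columns that we are free to choose.

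For large $n$, all boxes can be placed disjointly. The horizontal boxes do not depend on $n$. Place them in intervals of $Y$ separated, also cyclically, by at least four rows. Each leaves at least $200$ cyclically consecutive columns free. The rows of a vertical box meet at most one horizontal box, so it has at least $199$ available positions. As in Section 4, the other vertical boxes exclude at most $132$ of them.

Let $S\subset X\times Y$ be any set that meets all these prescriptions. It is braced.

**Proposition 12.** *The polytope $P(p,q,S)$ is projectively unique.*

*Proof.* By Lemma 7, consider a realization $P(p',q',S)$. By Corollary 8 and Lemma 9, the sequence $(p'_k)_{k\in X\cap\mathbb Z}$ satisfies (1) with some constant $\mu$. The sequence $(q'_y)_{y\in Y}$ satisfies (1) with some constant $\nu$.

We use one consequence of (1). Suppose $(r_k)$ satisfies (1), and $f$ is affine with $f(r_k)=f(r_{k+1})$. The next three increments of $f$ then have the form $\Delta,\ \mu\Delta,\ (\mu^2-1)\Delta$. Therefore
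$$f(r_{k+4})-f(r_{k+1})=\mu\big(f(r_{k+3})-f(r_{k+1})\big). \tag{3}$$

*Step 1: the relation imposed by an ellipse box.* The function $\Psi$ is a nonconstant affine function of $(\gamma(x),\gamma(y))$. It is nonnegative on $S$ and vanishes at the twelve vertices
$$(c\pm u,\ y_0\pm\tfrac12),\qquad(c\pm v,\ y_0\pm\tfrac52),\qquad(c\pm w,\ y_0\pm\tfrac72),$$
where the signs are independent. So these vertices lie in a proper face. In the realization there are thus affine functions $f,g$ on the two factors such that $f+g$ is not identically zero on $\mathbb R^4$, but $f(p'_x)+g(q'_y)=0$ at these twelve labels.

The function $f$ is nonconstant. Otherwise $g$ would take one value at six vertices of $q'$, so it would be constant, and $f+g$ would be zero.

Write $\varphi(x)=f(p'_x)$. We have $g(q'_{y_0-1/2})=g(q'_{y_0+1/2})$, so (3) applies to $g$ and $q'$. We obtain
$$\varphi(c+z)=\varphi(c-z)\quad\text{for }z=u,v,w, \tag{4}$$
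$$\varphi(c+w)-\varphi(c+u)=\nu\big(\varphi(c+v)-\varphi(c+u)\big). \tag{5}$$

*Step 2: $\mu=\nu=2$.* For the first box in item 3, (4) gives $\varphi(3)=\varphi(4)$. Put $\Delta=\varphi(6)-\varphi(4)$. This is nonzero because $p'_3,p'_4,p'_6$ are not collinear. By (3), $\varphi(7)-\varphi(4)=\mu\Delta$. So (5) reads $-\mu\Delta=\nu(1-\mu)\Delta$, that is,
$$(\mu-1)(\nu-1)=1.$$

Recurrence (1) implies $e_{k-2}+e_{k+2}=(\mu^2-2)e_k$. Hence $(p'_{2k})$ satisfies (1) with constant $\mu^2-2$. The same argument for the second box in item 3 gives
$$(\mu^2-3)(\nu-1)=1.$$
Thus $\mu^2-3=\mu-1$, and $\mu\in\{2,-1\}$. If $\mu=-1$, then $p'_3=p'_0$, which is impossible. So $\mu=\nu=2$.

Both sequences now have constant second differences, and neither is collinear. After an affine map in each factor, we may assume that $q'=q$ and that $p'_k=\gamma(k)$ for all integers $k\in X$.

*Step 3: all $p'_x$ lie on the parabola.* Let $x,x+1\in X$, and write $p'_x=(s,t)$ and $p'_{x+1}=(s',t')$. By item 2, the chords $p'_xp'_{k+1}$ and $p'_{x+1}p'_k$ are parallel for at least three integers $k$. Indeed, one can take
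$$k=\lfloor x\rfloor+2,\ \lfloor x\rfloor+3,\ \lfloor x\rfloor+4\qquad\text{or}\qquad k=\lceil x\rceil-2,\ \lceil x\rceil-3,\ \lceil x\rceil-4,$$
whichever keeps $k$ and $k+1$ in $X$. For these $k$,
$$(k+1-s)(k^2-t')=(k-s')\big((k+1)^2-t\big).$$
The cubic terms cancel, so this is an identity of polynomials in $k$. Comparing coefficients of $k^2$ gives $s'=s+1$. Substituting $k=s-1$ gives $t=s^2$, and substituting $k=s'$ gives $t'=s'^2$.

Consequently $p'_x=\gamma(\sigma(x))$ for a map $\sigma:X\to\mathbb R$ that fixes the integers and satisfies $\sigma(x+1)=\sigma(x)+1$. Since $p'$ is a polygon, $\sigma$ preserves or reverses cyclic order. It fixes $0$, $1$ and $\max X$, so it is strictly increasing. Extend it to $\Lambda$ by the rule $\sigma(x+1)=\sigma(x)+1$. If $F=\mathbb Q$, the proof is already complete.

*Step 4: additivity.* Suppose $x,y,x+y\in\Lambda$. We claim that $\sigma(x+y)=\sigma(x)+\sigma(y)$. After integer translations we may assume $1\le x<2\le y<3$. Then $[0,x+y\mid x,y]$ is a test in item 2, and equality of the two slopes is the claim.

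In particular $\sigma(-x)=-\sigma(x)$ and $\sigma(1/K)=1/K$. Put $s_k=\sigma(\theta^k)>0$, so that $s_0=1$. Induction on $\sum|a_k|$ gives
$$\sigma\Big(\frac{a_0}K+\sum_{k=1}^\delta a_k\theta^k\Big)=\frac{a_0}K+\sum_{k=1}^\delta a_ks_k\qquad(|a_1|,\dots,|a_\delta|\le H). \tag{6}$$

*Step 5: powers of $\theta$.* Consider a box in item 4. Its function $\varphi(x)$ is a nonconstant polynomial of degree at most two in $\sigma(x)-2$. By (4), it takes the same value at $\sigma(u_k)>0$ and at $-\sigma(u_k)$. So its linear term vanishes and its quadratic term does not. Equation (5) with $\nu=2$ becomes
$$\sigma(u_k)^2+\sigma(w_k)^2=2\sigma(v_k)^2.$$
By (6) and (2), this says $s_{k+1}^2=s_ks_{k+2}$. Hence $s_k=s_1^k$ for $0\le k\le\delta$.

Applying (6) to $\Phi(\theta)=0$ gives $\Phi(s_1)=0$. Monotonicity gives $s_1\in[h/K,(h+1)/K]$, so $s_1=\theta$. By (6), $\sigma$ is the identity, and $p'=p$. ∎

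**Proof of Theorem 3.** Take the extra box to be a single row, with all its cells in $S$. The polytopes of Proposition 12 have coordinates in $F$ and at least $3n$ vertices. So they represent infinitely many types.

Suppose one of them has a realization over $G$. If $F=\mathbb Q$, there is nothing to prove. Otherwise consider the row of the extra box. The four lines from $\gamma(0)$ to $\gamma(1),\gamma(2),\gamma(3),\gamma(\theta)$ have slopes $1,2,3,\theta$. Their cross-ratio generates $\mathbb Q(\theta)$. By projective uniqueness it has the same value in the realization over $G$. Hence $F\subset G$. ∎

## 6. Subpolytopes of stacked polytopes

A *stacked* polytope is obtained from a simplex by repeatedly adding a vertex beyond one facet and beneath all others. The obstruction below, that such polytopes cannot approximate a ball, goes back to Shephard [Sh]. The idea of combining it with projective uniqueness is from [AP]. There the ball is approximated by a 3-face. Here it is approximated by vertices lying in a hyperplane section.

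**Lemma 13.** *Let $\hat Q\subset\mathbb R^5$ be the cone over a stacked 4-polytope $Q$. Let $\mathcal A\subset\mathbb R^5$ be an affine 3-space with any Euclidean metric. Then $C=\hat Q\cap\mathcal A$ cannot both contain a closed ball of radius $r=0.95$ and lie in the concentric open ball of radius $\rho=1.05$.*

*Proof.* The stacking process triangulates $Q$ so that every triangle lies in $\partial Q$. We claim that every tetrahedron $\tau$ of this triangulation satisfies
$$Q\cap\operatorname{aff}\tau=\tau. \tag{7}$$
This is clear if $\tau$ is a facet. Otherwise the relative interior of the section lies in the interior of $Q$, so it misses the boundary of $\tau$. It is connected and meets $\tau$, so it lies in $\tau$. This proves (7).

Suppose $C$ lies between the two balls. Choose a simplicial cone $\{\ell_1,\dots,\ell_5\ge0\}$ of the triangulation that contains their centre. Each point of the sphere of radius $\rho$ violates one of the five inequalities. Some inequality, say $\ell_1\ge0$, therefore fails on a cap with at least one fifth of the area. The plane $\Pi=\mathcal A\cap\ker\ell_1$ then has distance $t\le3\rho/5$ from the centre.

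By (7), $C\cap\Pi$ is defined in $\Pi$ by the other four inequalities. It contains a disc of radius $\sqrt{r^2-t^2}$ and lies in the concentric open disc of radius $\sqrt{\rho^2-t^2}$. One of the four inequalities fails on at least a quarter of the outer circle. This forces $\rho^2-t^2\ge2(r^2-t^2)$. Hence
$$1.805=2r^2\le\rho^2+t^2\le\tfrac{34}{25}\rho^2<1.5,$$
a contradiction. ∎

**Proof of Theorem 4.** Let $L$ be a large integer. Apply Proposition 12 with $F=\mathbb Q$ and $M=4L^2+2$, and with a square extra box. In coordinates $(x,y)$ centred in that box, its cells satisfy $|x|,|y|\le2L^2+1$. Prescribe that a cell is omitted exactly when both of its coordinates are even. Let $P$ be the resulting polytope. We show that its polar $P^*$ has the required property.

Identify linear forms on $\mathbb R^5$ with polynomials in $\langle1,x,x^2,y,y^2\rangle$. For each omitted cell $(a,b)$ of the extra box, the polynomial
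$$(x-a)^2+(y-b)^2-1 \tag{8}$$
is nonnegative on $S$. It vanishes at $(a\pm1,b)$ and $(a,b\pm1)$, which label four affinely independent vertices. So (8) is a facet form of $P$, and spans an extreme ray of the cone over $P^*$.

Put $\xi=x/L$ and $\eta=y/L$. Let $\mathcal A$ be the affine 3-space of polynomials
$$1+\xi^2+\eta^2-2t_1\xi-2t_2\eta-t_3(\xi^2+\eta^2-1),$$
with Euclidean coordinates $(t_1,t_2,t_3)$. It does not contain the zero polynomial. With $\alpha=a/L$ and $\beta=b/L$, the ray of (8) meets $\mathcal A$ at
$$\frac{(2\alpha,\ 2\beta,\ \alpha^2+\beta^2-1-L^{-2})}{\alpha^2+\beta^2+1-L^{-2}} .$$
Up to a uniform error $O(L^{-2})$, this is the inverse stereographic image of $(\alpha,\beta)$. The pairs $(\alpha,\beta)$ range over $\frac2L\mathbb Z^2\cap[-L,L]^2$. So the set $Z_L$ of these points tends to the unit sphere in the Hausdorff metric. Fix $L$ so large that the Hausdorff distance is less than $0.01$.

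Suppose a realization of $P^*$ is a subpolytope of a stacked 4-polytope $Q$. The polytope $P^*$ is projectively unique. After a linear isomorphism, the rays (8) are therefore extreme rays of $\hat Q$. Hence every point of $Z_L$ is an extreme point of $C=\hat Q\cap\mathcal A$.

The set $C$ contains $\operatorname{conv}Z_L$, and thus the ball of radius $0.95$ about the origin of $\mathcal A$. Suppose it contained a point $z$ of norm $1.05$. By convexity it would contain the ball of radius $0.95/21>0.01$ about $z/|z|$. A point of $Z_L$ would then be interior to $C$, which is impossible. So $C$ lies in the open ball of radius $1.05$, contradicting Lemma 13. ∎

## 7. Higher dimensions

**Proof of Theorem 5.** A pyramid over a projectively unique polytope is projectively unique: extend the linear equivalence of the bases by sending apex to apex. Taking pyramids also preserves inscribedness, the fields of realizability, and inequivalence of combinatorial types. This extends Theorems 2 and 3.

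By Lemma 11, the projective transformations fixing every vertex of the $(d-4)$-fold pyramid over $P_n$ form a group of dimension $d-4$. Its realization space therefore has dimension
$$d(d+2)-(d-4)=d(d+1)+4.$$

To avoid joins we use McMullen's vertex splitting [Mc], and include a direct proof for our case. Let $r=d-3\ge2$, and let $w_s\in\mathbb R^5$ be the vertex vectors of $P_n$. Fix $I\times J\subset S$ as in Lemma 11, and a vertex $v$ whose column is not in $I$. Choose vectors $f_1,\dots,f_r$ that span $\mathbb R^{r-1}$ and sum to zero. Replace $w_v$ by the $r$ vectors
$$u_k=(w_v,f_k)\in\mathbb R^5\oplus\mathbb R^{r-1}.$$
Together with the other $w_s$, these are the vertex vectors of a $d$-polytope. The $u_k$ form a simplex face. For each $k$, the quotient by the face $\{u_l:l\ne k\}$ is $P_n$, with $u_k$ in the role of $v$.

Let $E$ be the space of linear forms, viewed as functions on the vertex labels. Let $E_k$ be the subspace vanishing at all $u_l$ with $l\ne k$, and $E_0$ the subspace vanishing at all $u_l$. Since the $u_k$ are independent, $E=E_1+\dots+E_r$. Define $E',E'_k,E'_0$ in the same way for another realization.

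Projective uniqueness of $P_n$ gives positive functions $\lambda_k$ on the labels with $E'_k=\lambda_kE_k$. It follows that $E'_0=\lambda_kE_0$, so multiplication by $\lambda_k/\lambda_1$ preserves $E_0$. Equivalently, the images of the $w_s$, $s\ne v$, in $\mathbb R^5/\langle w_v\rangle$ are eigenvectors of a linear map, with eigenvalues $\lambda_k(s)/\lambda_1(s)$.

The proof of Lemma 11 applies in this quotient, because $w_v$ is not in the span of any rectangle of $I\times J$. So this map is scalar. After rescaling, the $\lambda_k$ agree on all $s\neq v$. Extend their common value to a function $\lambda$ by setting $\lambda(u_k)=\lambda_k(u_k)$. Then $E'=\lambda E$, which means that the two realizations are projectively equivalent.

Finally, consider a linear map that has every vertex vector as an eigenvector. It is scalar on $\mathbb R^5$ by Lemma 11. The relation $\sum_k u_k=rw_v$ and the independence of the $u_k$ then make it scalar everywhere. A join admits a nonscalar map of this kind, so our polytope is not a join. ∎
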